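\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\makeatletter
\def\paragraph{\@startsection{paragraph}{4}\z@{.5\linespacing\@plus.7\linespacing}{-.5em}{\normalfont\itshape}}
\makeatother

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title{Large Deviations for Cartan Actions and Equidistribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

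\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
We study large deviations for the action of a maximal split torus of rank $r\geq2$ on a homogeneous space of finite volume.

For $\SL_3(\Z)\backslash\SL_3(\R)$ and for irreducible quotients of $\SL_2(\R)^r$ we find the exact logarithmic asymptotics of the tail of an orbit integral, from the central limit scale up to the scale of the volume. The tail has a phase transition. Beyond it the rate is concave, and it is given by an isoperimetric problem for the root system. For $\SL_n(\Z)\backslash\SL_n(\R)$ with $n$ prime we find the rate up to a factor which tends to $1$ as $n\to\infty$.

For all split groups we prove an optimal concentration inequality. We apply these results to measures with sub-optimal bounds on Bowen balls. The distance of their orbit averages from the Haar measure, and the mass that these averages lose, are bounded by a multiple of the $r$-th power of the deficit in the exponent.
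\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Cartan Actions and Orbit Integrals}\label{sec:setting}
Let $G$ be a connected semisimple real linear group which is split of rank $r\geq2$. Let $\Gamma<G$ be an irreducible lattice, and denote by $m$ the Haar probability measure on $Y\coloneqq\Gamma\backslash G$. Fix a connected split Cartan subgroup $A=\exp\mathfrak a$, with roots $\Phi$ and positive roots $\Phi^+$. We use the simple roots as coordinates on $\mathfrak a$. Thus $\mathfrak a=\R^r$, the roots are integer vectors, and $|\cdot|$ is Lebesgue measure. Write $a_v\coloneqq\exp v$ and $T_vy\coloneqq ya_v^{-1}$.

For a bounded Lipschitz function $\varphi\colon Y\to\R$ with $m(\varphi)=0$ and a bounded measurable set $Q\subset\R^r$ we consider
\[
S(Q)\coloneqq\int_Q\varphi\circ T_v\dif v .
\]
Two numbers govern its upper tail,
\[
\sigma^2\coloneqq\int_{\R^r}m(\varphi\cdot\varphi\circ T_v)\dif v,\qquad \beta\coloneqq\sup_\mu\mu(\varphi),
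\]
where $\mu$ runs over the $A$-invariant probability measures. For example, $\beta>0$ if $\varphi$ has a positive mean on some compact $A$-orbit.

An $A$-invariant measure has \emph{zero entropy} if every $T_v$ has entropy zero with respect to it. We call $Y$ \emph{rigid} if every $A$-invariant ergodic probability measure other than $m$ has zero entropy. The space $\SL_n(\Z)\backslash\SL_n(\R)$ is rigid for each prime $n\geq3$, by Einsiedler, Katok and Lindenstrauss \cite[Corollary 1.4]{EKL}. So are the compact quotients attached to division algebras of odd prime degree over $\mathbb Q$, see \cite{ELMV}. All irreducible quotients of $\SL_2(\R)^r$ are rigid by Lindenstrauss \cite[Theorems 1.1 and 2.1]{Lin}.

For $Q\subset\R^r$ bounded and non-empty put
\[
h_Q(\alpha)\coloneqq\sup_{v\in Q}\alpha(v),\qquad \per(Q)\coloneqq\sum_{\alpha\in\Phi}h_Q(\alpha).
\]
The points which follow a given orbit at all times $v\in Q$ form a Bowen ball of measure about $e^{-\per(Q)}$. This leads to the isoperimetric constant
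\[
w\coloneqq\min\left\{\per(K)/|K|^{1/r}\mid K\text{ a convex body}\right\}.
\]
Fix a minimizer $W$ with $0$ in its interior. Necessarily $W=\bigcap_{\alpha}\{\alpha\leq h_W(\alpha)\}$. We shall see that for $\SL_3(\R)$ one can take the hexagon $W=\{\max_\alpha\alpha\leq1\}$, with $w=2\sqrt3$. For $\SL_2(\R)^r$ one can take $W=[-1,1]^r$, with $w=r$.

\subsection{Large Deviations}
For a convex body $Q$ let $V_Q$ be the largest volume of a homothetic copy of $W$ inside $Q$. The following is our main result in the cases where it is exact.

\begin{thm*}[Theorem \ref{thm:main}]
Let $G$ be $\SL_3(\R)$ or $\SL_2(\R)^r$, and let $Y$ be rigid. Assume that $\varphi$ has compact support and that $\sigma,\beta>0$. If $t=t_N$ satisfies $t/N^{r/2}\to\infty$ and $\limsup t/N^r<\beta V_Q$, then
\[
-\log m\bigl(S(NQ)\geq t\bigr)\sim\min_{0\leq x\leq t}\left[\frac{(t-x)^2}{2\sigma^2|NQ|}+w\left(\frac x\beta\right)^{1/r}\right].
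\]
\end{thm*}

For instance, on $\SL_3(\Z)\backslash\SL_3(\R)$ we get for all $0<\eta<\beta$
\[
\lim_{N\to\infty}\frac1N\log m\left(\frac{S(NW)}{|NW|}\geq\eta\right)=-6\sqrt{\eta/\beta}.
\]
The first term in the minimum is the price of a small bias spread over all of $NQ$. The second is the price of a \emph{droplet}, a region of shape $W$ and volume $x/\beta$ in which the orbit follows a measure with $\mu(\varphi)\approx\beta$. At a critical multiple of $N^{r^2/(2r-1)}$ the minimizing ratio $x/t$ jumps from $0$ to $(2r-2)/(2r-1)$.

An upper bound of the correct order requires no rigidity.

\begin{thm*}[Theorem \ref{thm:conc}]
For every $Y$ and $\varphi$ as in \S\ref{sec:setting} there are $C,c>0$ with the following property. If $Q$ is covered by $V\geq1$ unit cubes, then for all $t>0$
\[
m\bigl(|S(Q)|\geq t\bigr)\leq C\exp\left[-c\min\left(t^2/V,\;t^{1/r}\right)\right].
\]
\end{thm*}

Our starting point is the work of Khayutin \cite{Kha}. He derived large deviation bounds for a single $p$-adic semisimple element from a norm gap and a Markov property. Kim and Mor \cite{KM} have recently proved a sub-Gaussian bound for a single real element. For the whole group $A$, Bj\"orklund and Gorodnik \cite{BG} proved a central limit theorem, using the multiple mixing of \cite{BEG}.

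To compare, consider a deviation $\eta$ of the average over $NQ$. Averaging a one-parameter bound over parallel lines gives $e^{-c\eta^2N}$. Multiparameter martingale inequalities, where they apply, give $e^{-c\eta^{2/r}N}$, see \cite{Gir}. The true order is $e^{-c\eta^{1/r}N}$. Usuki \cite{Usu1,Usu2} bounded the dimension of sets of points whose empirical measures under a rank two action have small entropy, and combined this with measure rigidity. His estimates do not identify a rate.

The form of our rate function is familiar elsewhere. It occurs for independent variables with stretched exponential tails \cite{Nag,BKLP}, and for Wulff droplets in the Ising model \cite{DKS,BCK}.

The main theorem has three limitations. For the other rigid spaces we prove the upper bound on the measure only with a constant $0<w_*\leq w$ in place of $w$. We show that $w_*/w\to1$ for $\SL_n(\R)$ as $n\to\infty$, but we do not obtain the exact rate for $n\geq5$. Next, the assumption that $\varphi$ has both compact support and mean zero makes the cusp neutral; it is no restriction when $Y$ is compact. Finally, the convergence is ineffective, because we use measure classification.

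\subsection{Equidistribution and Non-Escape of Mass}
A central question in \cite{Kha} is how much equidistribution follows from a sub-optimal bound on the mass of Bowen balls. Denote by $B_\rho(Q)$ the Bowen ball of radius $\rho$ over $Q$, see \S\ref{sec:bowen}.

\begin{thm*}[Theorem \ref{thm:equi}]
Let $\nu_N$ be a tight sequence of probability measures, not necessarily invariant. Assume that for some $\rho>0$ and $0<\theta\leq1$
\[
\sup_y\nu_N\bigl(yB_\rho(NW)\bigr)\leq e^{-\theta\per(W)N+o(N)}.
\]
Let $\mu$ be a weak-$*$ limit of the averages of $(T_v)_*\nu_N$ over $v\in NW$.

Then $1-\mu(Y)\ll(1-\theta)^r$, and $|\mu(f)-m(f)|\ll_f(1-\theta)^r$ for compactly supported Lipschitz $f$. If $Y$ is a compact rigid quotient of $\SL_3(\R)$ or $\SL_2(\R)^r$, then
\[
\mu\geq\bigl(1-(1-\theta)^r\bigr)m,
\]
and this is sharp for every $\theta$.
\end{thm*}

For a single element, the entropy deficit appears with exponent $1/2-\eps$ or $1/2$ in the bounds for $|\mu(f)-m(f)|$ of \cite{Kha,KM}, and with exponent $1$ in the bound for the lost mass of \cite{Kha}. In higher rank, the entropy method of Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} gives a Haar weight which is linear in the exponent.

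\subsection{The Method}
The spectral gap of a single root subgroup $\SL_2$ makes the two sides of a root hyperplane almost independent. This replaces the Markov property of \cite{Kha}, and it yields the concentration inequality.

The exact rate is a harder matter. Rigidity tells us that a deviating orbit contains many small cells on which it has almost no freedom. These cells may be scattered, and the constraints they impose may be redundant. We expose the cells one after another and count a constraint only when it enlarges the region exposed so far. The problem is to find a good order of exposure.

We read this order off the Brenier map onto the union of the cells. The determinant estimate which follows is the one in Gromov's proof of the isoperimetric inequality, in the form given by Serre \cite{Ser} for divergence-free tensors.

\section{Bowen Balls and Decoupling}
\subsection{Standing Assumptions}
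We keep the notation of \S\ref{sec:setting}. Lipschitz constants refer to a left invariant Riemannian metric on $G$. In this section and the next, $Y$ need not be rigid, and implied constants depend on $\varphi$ only through bounds for its supremum and its Lipschitz constant.

Choose root vectors $E_\alpha$ such that $E_{\pm\alpha}$ belong to an $\mathfrak{sl}_2$-triple, and set $u_\alpha(s)\coloneqq\exp(sE_\alpha)$. We equip the Lie algebra with the maximum norm for the coordinates on $\mathfrak a$ and the vectors $E_\alpha$. The Haar measure of $G$ compatible with $m$ is $m_G$.

\subsection{Bowen Balls}\label{sec:bowen}
Put $O_\rho\coloneqq\exp\{\|X\|<\rho\}$. For a non-empty compact $Q\subset\R^r$ put
\[
B_\rho(Q)\coloneqq\bigcap_{v\in Q}a_v^{-1}O_\rho a_v .
\]
Then $T_v(yg)\in(T_vy)O_\rho$ for $g\in B_\rho(Q)$ and $v\in Q$.

\begin{lem}\label{lem:bowen}
There is $\rho_0>0$ such that for $\rho,\rho'\leq\rho_0$ and every $Q$
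\[
B_\rho(Q)=\exp\left\{X\mid \|X_{\mathfrak a}\|<\rho,\ |X_\alpha|<\rho e^{-h_Q(\alpha)}\text{ for all }\alpha\right\},
\]
\[
m_G(B_\rho(Q))\asymp\rho^{\dim G}e^{-\per(Q)},\qquad B_\rho(Q)B_{\rho'}(Q)\subseteq B_{\rho+2\rho'}(Q).
\]
\end{lem}
\begin{proof}
The exponential map is injective on the matrices with small eigenvalues, and this set is invariant under conjugation. This gives the first formula. The density of $m_G$ in exponential coordinates is conjugation invariant, which gives the second. The third follows from $O_\rho O_{\rho'}\subseteq O_{\rho+2\rho'}$.
\end{proof}

\subsection{Decoupling}
\begin{defi}
Let $\Lambda\geq1$. A function $F\colon Y\to\mathbb C$ is \emph{$\Lambda$-local on $Q$} if $|F|\leq1$ and
\[
|F(yu_\alpha(s))-F(y)|\leq\Lambda e^{h_Q(\alpha)}|s|\qquad\text{for all }y,\alpha,s.
\]
Two sets $Q,Q'$ are \emph{$L$-apart} if $\inf_{Q'}\alpha-\sup_Q\alpha\geq L$ for some root $\alpha$. A finite family of sets is \emph{$L$-separated} if each subfamily with at least two members splits into two non-empty parts whose unions are $L$-apart.
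\end{defi}

If $\chi$ is Lipschitz and $|\chi|\leq1$, then $\chi(S(Q))$ is $O(1+\operatorname{Lip}(\chi)|Q|)$-local on $Q$. A product of local functions is local on the union of the sets, and the constants add up. Cubes in a grid with gaps of width $L$ form an $L$-separated family.

\begin{prop}\label{prop:dec}
There is $\delta>0$ with the following property. If $Q_1,\dots,Q_J$ are $L$-separated and $F_j$ is $\Lambda$-local on $Q_j$, then
\[
\Bigl|m\Bigl(\prod_jF_j\Bigr)-\prod_jm(F_j)\Bigr|\ll J^2\Lambda e^{-\delta L}.
\]
\end{prop}
\begin{proof}
By successive splitting it is enough to treat $J=2$. After composing with some $T_v$ we have $h_{Q_1}(\alpha)\leq-L/2$ and $h_{Q_2}(-\alpha)\leq-L/2$. Put $R=e^{L/4}$ and let $\nu_\pm$ be the uniform probability measure on $u_{\pm\alpha}([-R,R])$. Averaging $F_1$ over $\nu_+$, or $F_2$ over $\nu_-$, changes it by at most $\Lambda/R$. It therefore suffices to bound $\|\pi(\nu_+*\nu_-)\|$ by a negative power of $R$, where $\pi$ is the representation of $G$ on $L^2_0(Y)$.

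The representation $\pi$ has a strong spectral gap, see \cite[Introduction]{KS}. By \cite{CHH}, some even power $\pi^{\otimes2q}$ is then weakly contained in the regular representation $\lambda_G$. We use Nevo's transfer argument \cite{Nev}. For real unit vectors $f,f'$ and a probability measure $\nu$, Jensen's inequality gives
\[
\langle\pi(\nu)f,f'\rangle^{2q}\leq\int\langle\pi(g)f,f'\rangle^{2q}\dif\nu(g)\leq\|\lambda_G(\nu)\|.
\]
Let $H$ be the group generated by $u_{\pm\alpha}$. The restriction of $\lambda_G$ to $H$ is a multiple of $\lambda_H$.

The group $H$ acts on the projective line, where $u_\alpha(s)$ adds $s$ to $x$ and $u_{-\alpha}(s)$ adds $s$ to $1/x$. Put $H_1=\{h\mid|h.0|\leq1\}$. For every $h$ we have $\nu_+\{u\mid uh\in H_1\}\leq1/R$ and $\nu_-\{u\mid uh\notin H_1\}\leq1/R$. By Jensen's inequality the operators $1_{H_1}\lambda_H(\nu_+)$ and $1_{H\setminus H_1}\lambda_H(\nu_-)$ have norm at most $R^{-1/2}$. Splitting an inner product over $H_1$ and its complement, we get $\|\lambda_H(\nu_+*\nu_-)\|\leq2R^{-1/2}$.
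\end{proof}

\begin{cor}\label{cor:indep}
Let $Q_1,\dots,Q_J$ be $L$-separated and $V\geq\max(J,\sum|Q_j|)$. Put $Z=\sum S(Q_j)$, and let $Z'$ be a sum of independent copies of the variables $S(Q_j)$. Then for all $t$
\[
\Prob(Z'\geq t+1)-O(V^4e^{-\delta L})\leq m(Z\geq t)\leq\Prob(Z'\geq t-1)+O(V^4e^{-\delta L}).
\]
\end{cor}
\begin{proof}
Take $F_j=e^{i\xi S(Q_j)}$. The characteristic functions of $Z$ and $Z'$ differ by $O(V^3(1+|\xi|)e^{-\delta L})$. Both variables are $O(V)$. The indicator of an interval of length $O(V)$, smoothed at unit scale, has Fourier transform $O(V(1+|\xi|)^{-3})$. Now apply Fourier inversion.
\end{proof}

Any $j$ points of diameter $d$ split into two groups which are $\gg d/j$ apart. Joint cumulants vanish for independent groups. So by Proposition \ref{prop:dec} the joint cumulant of $\varphi\circ T_{v_1},\dots,\varphi\circ T_{v_j}$ decays exponentially in $d$, as in \cite{BG}. Integrating, we find that the $j$-th cumulant satisfies
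\begin{equation}\label{eq:cum}
\operatorname{cum}_j(S(Q))\ll_j|Q|,\qquad\text{hence}\qquad\|S(Q)\|_j^2\ll_j|Q|+1.
\end{equation}
For $Q$ convex of diameter $O(b)$, $b\geq1$, the case $j=2$ also gives
\begin{equation}\label{eq:var}
m\bigl(S(Q)^2\bigr)=\sigma^2|Q|+O(b^{r-1}).
\end{equation}

\section{Concentration}
We use Bernstein's method of blocks. Write $\|Z\|_{\psi_1}\coloneqq\inf\{s\mid\E e^{|Z|/s}\leq2\}$. For independent centered variables, Talagrand's inequality \cite[Theorem 6.21]{LT} states that
\[
\Bigl\|\sum Z_j\Bigr\|_{\psi_1}\ll\Bigl\|\sum Z_j\Bigr\|_1+\bigl\|\max_j|Z_j|\bigr\|_{\psi_1}.
\]
For $J$ variables the last term is $\ll\log(J+1)\max_j\|Z_j\|_{\psi_1}$.

\begin{lem}\label{lem:psi}
If $Q$ lies in a cube of side $b\geq1$, then $\|S(Q)\|_{\psi_1}\ll b^{r-1}$.
\end{lem}
\begin{proof}
Let $n(b)$ be the supremum of $b^{1-r}\|S(Q)\|_{\psi_1}$ over such $Q$. Trivially $n(b)\ll b$. Fix an integer $M\geq2$ and let $b\geq M$. Divide the cube into $M^r$ equal cubes, and sort these into $2^r$ classes by the parities of their coordinates. Each class is $b/M$-separated.

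Let $Z$ be the contribution of one class to $S(Q)$, and $Z'$ its independent version. By Talagrand's inequality and \eqref{eq:cum},
\[
\|Z'\|_{\psi_1}\ll b^{r/2}+(\log M)\,n(b/M)(b/M)^{r-1}.
\]
Put $s=\|Z'\|_{\psi_1}+C_1Mb^{r-1}$. We integrate Corollary \ref{cor:indep}, for $\pm\varphi$, over the range $|Z|\leq Cb^r$ and get
\[
m\bigl(e^{|Z|/s}\bigr)\ll1+b^{4r}e^{-\delta b/M}e^{Cb^r/s}.
\]
If $C_1\geq2C/\delta$ and $b\geq b_0(M)$, the right side is at most $2$. Hence $\|Z\|_{\psi_1}\ll s$. Since $r\geq2$, we obtain
\[
n(b)\leq C'M+C'(\log M)M^{1-r}n(b/M)\qquad(b\geq b_0(M)),
\]
with $C'$ independent of $M$. Choose $M$ so that the last coefficient is at most $1/2$, and iterate.
\end{proof}

Let $Q$ be as in the lemma and $|\theta|\leq cb^{1-r}$. Taylor's formula, the Cauchy--Schwarz inequality and \eqref{eq:cum} give
\begin{align}
\log m\bigl(e^{\theta S(Q)}\bigr)&\ll\theta^2(|Q|+1),\label{eq:mgf1}\\
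\log m\bigl(e^{\theta S(Q)}\bigr)&=\tfrac12\theta^2m\bigl(S(Q)^2\bigr)+O\bigl(|\theta|^3b^{3r/2}\bigr).\label{eq:mgf2}
\end{align}

\begin{thm}\label{thm:conc}
If $Q$ is covered by $V\geq1$ unit cubes, then for all $t>0$
\[
m\bigl(|S(Q)|\geq t\bigr)\ll\exp\left[-c\min\left(t^2/V,\;t^{1/r}\right)\right].
\]
\end{thm}
\begin{proof}
Denote the minimum by $k$; we may assume it is large. Put $b=k+(4/\delta)\log V$. As $t\geq\max(k^r,\sqrt V)$, we have $b^r\ll t$. Hence $t/b^{r-1}\gg b\geq k$.

Cut $Q$ by a grid of side $b$ into $O(V)$ pieces, and sort them into parity classes. For each class the error in Corollary \ref{cor:indep} is $O(e^{-\delta k})$. By \eqref{eq:mgf1} the independent version satisfies $\log\E e^{\theta Z'}\ll\theta^2V$ for $|\theta|\leq cb^{1-r}$. Markov's inequality bounds $\Prob(|Z'|\geq2^{-r}t-1)$ by $2\exp[-c'\min(t^2/V,t/b^{r-1})]$, as required.
\end{proof}

\begin{prop}[The Gaussian range]\label{prop:mdp}
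Assume $\sigma>0$. Let $Q_N$ be convex, of diameter $O(N)$ and of volume at least $N^r/\log^2N$. Suppose that $t=t_N$ and $k\coloneqq t^2/|Q_N|$ satisfy $k\to\infty$ and $k=o(t^{1/r})$. Then
\[
-\log m\bigl(S(Q_N)\geq t\bigr)\sim k/(2\sigma^2).
\]
\end{prop}
\begin{proof}
The hypotheses imply $\log N=o(t^{1/r})$ and $t^{1/r}=o(N^{2/3})$. Choose $L$ and $b$ with $\max(k,\log N)=o(L)$, $L=o(b)$ and $b=o(t^{1/r})$. In each cell of a grid of side $b$ which lies inside $Q_N$, keep the concentric cube of side $b-L$.

The rest of $Q_N$ is covered by $o(|Q_N|)$ unit cubes. By Theorem \ref{thm:conc}, for all fixed $\eps,C>0$ it contributes more than $\eps t$ in absolute value with probability $o(e^{-Ck})$. The error in Corollary \ref{cor:indep} for the kept cubes is also $o(e^{-Ck})$.

Let $Z'$ be the independent version of their sum. For fixed $\tau\in\R$ put $\theta=\tau k/t$, so that $\theta b^{r-1}\to0$. By \eqref{eq:var} and \eqref{eq:mgf2}, $\log\E e^{\theta Z'}=(\sigma^2\tau^2/2+o(1))k$. The G\"artner--Ellis theorem shows that $Z'/t$ satisfies a large deviation principle with speed $k$ and rate $x^2/(2\sigma^2)$. The claim follows.
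\end{proof}

\section{An Isoperimetric Inequality for Scattered Sets}
This section is purely Euclidean. A \emph{cell} is an integer translate of $\Delta\coloneqq[0,1]^r$.

\begin{defi}
For a sequence of distinct cells $\Delta_1,\dots,\Delta_J$ put $K_j\coloneqq\Delta_1\cup\dots\cup\Delta_j$ and $K_0\coloneqq\emptyset$. The \emph{gain} of the sequence is
\[
\gain\coloneqq\sum_{j=1}^J\Bigl[\per(K_j)-\min_{z\in\Delta_j}\per(K_{j-1}\cup\{z\})\Bigr].
\]
\end{defi}
The gain is the part of $\per(K_J)$ which is not spent on reaching new cells. In particular, $0\leq\gain\leq\per(K_J)$.

\begin{defi}
For a continuous compactly supported probability density $p$ on $\R^r$ put
\[
p_\alpha(u)\coloneqq\int_\R p(u+s\alpha)\dif s,\qquad\Theta(u)\coloneqq\sum_{\alpha\in\Phi^+}p_\alpha(u)\,\alpha\otimes\alpha,
\]
\[
I(p)\coloneqq\int(\det\Theta)^{1/(r-1)}\dif u,\qquad w(p)\coloneqq r\,I(p)^{1-1/r}.
\]
Finally, set $w_*\coloneqq\sup_pw(p)$.
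\end{defi}
The function $\det\Theta$ is positive wherever $p$ is. It has compact support, because two non-parallel cylinders over $\operatorname{supp}p$ have bounded intersection.

\begin{prop}\label{prop:iso}
For every $p$ and $\eps>0$ there is $C_0$ with the following property. Let $M\geq1$ and let $E\subseteq[-M,M]^r$ be a non-empty union of cells. Then some sequence of cells of $E$ satisfies
\[
\gain\geq w(p)|E|^{1/r}-\eps M
\]
and is contained in a connected union of at most $C_0M$ cells.
\end{prop}
\begin{proof}
Put $\varrho=(\det\Theta)^{1/(r-1)}/I(p)$. We use the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vil}. They provide a continuous $f\colon E\to\R$ such that the gradient of the convex function
\[
\psi(u)\coloneqq\max_{z\in E}\bigl(\langle u,z\rangle-f(z)\bigr)
\]
maps $\varrho\dif u$ to normalized Lebesgue measure on $E$. Moreover, its Alexandrov Hessian satisfies $\det D^2\psi=|E|\varrho$ almost everywhere on $\{\varrho>0\}$. Wherever $\nabla\psi(u)$ exists, it is the point of $E$ at which the maximum is attained.

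Choose $s_0$ so that $u+s\alpha\notin\operatorname{supp}\varrho$ whenever $u\in\operatorname{supp}p$, $\alpha\in\Phi$ and $|s|>s_0$. Consider points $u$ at which $\psi$ is differentiable, and such that the Hessian exists almost everywhere on each line $u+\R\alpha$. Almost every $u$ is of this kind. Let $\mathcal X_u\subseteq E$ consist of the points $\nabla\psi(u+s\alpha)$ with $\alpha\in\Phi$ and $0\leq s\leq s_0$. Define
\[
g(u)\coloneqq\sum_{\alpha\in\Phi}\int_0^{s_0}\bigl\langle D^2\psi(u+s\alpha)\alpha,\alpha\bigr\rangle\dif s.
\]

\paragraph{An order with gain at least $g(u)$.}
Put $f_u(z)=f(z)-\langle u,z\rangle$. List the cells of $E$ which meet $\mathcal X_u$ in increasing order of the minimum of $f_u$ on them. Let $z_j\in\Delta_j$ be a point where this minimum is attained. With the convention $h_\emptyset=-\infty$, the gain is at least the total length of the intervals
\[
\mathcal I_{j,\alpha}\coloneqq\bigl[\max(h_{K_{j-1}}(\alpha),\alpha(z_j)),\ h_{K_j}(\alpha)\bigr].
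\]

Let $z=\nabla\psi(u+s\alpha)$ with $0<s\leq s_0$, and let $j$ be the first index with $h_{K_j}(\alpha)\geq\alpha(z)$. Then $z\notin K_{j-1}$, so $f_u(z)\geq f_u(z_j)$. But $z$ minimizes $f_u-s\alpha$ on $E$. Hence $\alpha(z)\geq\alpha(z_j)$, and $\alpha(z)\in\mathcal I_{j,\alpha}$.

Thus $\bigcup_j\mathcal I_{j,\alpha}$ contains the values of the non-decreasing function $s\mapsto\alpha(\nabla\psi(u+s\alpha))$, which is defined almost everywhere on $(0,s_0]$. The outer measure of this set of values is at least the integral of the derivative. Summing over $\alpha$ gives $\gain\geq g(u)$. In particular, $g(u)\ll M$.

\paragraph{The mean of $g$.}
By Fubini's theorem and the inequality of the means,
\begin{align*}
\int g\,p\dif u&\geq\int_{\varrho>0}\tr(\Theta D^2\psi)\dif u\\
&\geq r\int(\det\Theta)^{1/r}(|E|\varrho)^{1/r}\dif u=w(p)|E|^{1/r}.
\end{align*}

\paragraph{The length of $\mathcal X_u$.}
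Let $\psi_i\to\psi$ be mollifications. They are convex, $|\nabla\psi_i|\ll M$, and $\nabla\psi_i\to\nabla\psi$ wherever $\nabla\psi$ exists. So the sum of the total variations of the curves forming $\mathcal X_u$ is at most
\[
\ell(u)\coloneqq\liminf_{i\to\infty}\sum_{\alpha\in\Phi}\int_0^{s_0}\bigl|D^2\psi_i(u+s\alpha)\alpha\bigr|\dif s.
\]
The norm of $D^2\psi_i$ is bounded by its trace. By the divergence theorem, the integral of the trace over a fixed ball is $O(M)$. Fatou's lemma gives $\int\ell\,p\dif u\ll_pM$.

All the curves start at $\nabla\psi(u)$. Hence the cells meeting $\mathcal X_u$ lie in a connected union of $O(\ell(u)+1)$ cells. If $\eps'$ is small in terms of $\eps$ and $p$, there is $u$ with
\[
g(u)-\eps'\ell(u)\geq w(p)|E|^{1/r}-\eps M.
\]
For this $u$ the gain is as claimed, and $\ell(u)\ll_{p,\eps}M$.
\end{proof}

\begin{prop}\label{prop:const}
We have $0<w_*\leq w$. Furthermore,
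\begin{enumerate}[label=(\alph*)]
\item for $\SL_3(\R)$, $w_*=w=2\sqrt3$;
\item for $\SL_2(\R)^r$, $w_*=w=r$;
\item for $\SL_n(\R)$, $w_*\sim w\sim n^2$ as $n\to\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Proposition \ref{prop:iso} to the cells contained in a large dilate of $W$, and use $\gain\leq\per(E)$. This gives $w(p)\leq w$.

(a) Any two positive roots $\alpha,\alpha'$ form a basis of $\Z^2$. Hence $\det\Theta$ is the sum of the three products $p_\alpha p_{\alpha'}$. In the coordinates given by this basis, $p_\alpha$ and $p_{\alpha'}$ are the two marginals of $p$, so their product has integral $1$. Thus $I(p)=3$ and $w(p)=2\sqrt3$. The hexagon has $\per=6$ and area $3$, so $w\leq2\sqrt3$.

(b) For a product density $\det\Theta=p^{r-1}$, so $w(p)=r$. The cube shows that $w\leq r$.

Part (c) is proved in Appendix \ref{app}.
\end{proof}

\section{The Cost of a Droplet}
For a probability measure $\nu$ on $Y$ write $\nu^Q\coloneqq|Q|^{-1}\int_Q(T_v)_*\nu\dif v$. Weak-$*$ limits are taken against $C_c(Y)$, and $N$ may run through any sequence tending to infinity. The next theorem does not assume rigidity.

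\begin{thm}\label{thm:cost}
Let $Q_N$ be convex sets of diameter $O(N)$ with $|Q_N|/N^r\to V>0$. Let $\nu_N\leq e^{\kappa N+o(N)}m$ be probability measures such that $\nu_N^{Q_N}\to\mu$. If $\mu_0\leq\mu$ is an $A$-invariant measure of zero entropy, then
\[
w_*\bigl(V\mu_0(Y)\bigr)^{1/r}\leq\kappa.
\]
\end{thm}

\subsection{Words}
The hyperplanes $\alpha\in\Z$ cut $\Delta$ into convex polytopes. Let $\mathcal V$ be the finite set of their vertices. Fix $\rho=\rho_0/5$. Given a finite set $\Pi\subset G$, a \emph{word} is a tuple $\omega\in(\Gamma\Pi)^{\mathcal V}$. For $L\in\mathbb N$ it defines the open set
\[
U_L(\omega)\coloneqq\left\{\Gamma g\mid ga_{Le}^{-1}\in\omega_eO_\rho\text{ for all }e\in\mathcal V\right\}.
\]

\begin{lem}\label{lem:words}
Let $\mu_0$ be a finite $A$-invariant measure of zero entropy, and let $\eps>0$. There is $\Pi$ with the following property. For every $\eta>0$ and all large $L$, some union of at most $e^{\eta L}$ sets $U_L(\omega)$ has $\mu_0$-measure greater than $\mu_0(Y)-\eps$.
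\end{lem}
\begin{proof}
We may assume that $\mu_0$ is a probability measure. Take a compact $\Omega$ with $\mu_0(\Omega)>1-\eps/(2|\mathcal V|)$. Choose $\Pi$ and a measurable section $s\colon\Omega\to\Pi O_\rho$ of the projection $G\to Y$.

Fix $e\in\mathcal V\setminus\{0\}$. Let $\tau(y)$ be the first return time of $y\in\Omega$ to $\Omega$ under $T_e$. Define $\gamma(y)\in\Gamma$ by $s(y)a_{\tau e}^{-1}=\gamma(y)s(T_{\tau e}y)$. For a given value of $\tau$ there are at most $e^{O(\tau)}$ values of $\gamma$, and $\tau$ is integrable by Kac's lemma. Hence the partition $\xi$ formed by $Y\setminus\Omega$ and the level sets of $(\tau,\gamma)$ has finite entropy.

By assumption, the entropy of $\bigvee_{i=0}^{L-1}T_e^{-i}\xi$ is $o(L)$. So $e^{o(L)}$ of its atoms cover a set of measure $1-o(1)$. If $y$ and $T_{Le}y$ lie in $\Omega$, then $s(y)a_{Le}^{-1}=\gamma_es(T_{Le}y)$, where $\gamma_e$ is the product of the return elements. This product is determined by the atom of $y$.

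Do this for all $e$, and put $\gamma_0=1$. Outside a set of measure $\eps/2+o(1)$ we get $e^{o(L)}$ tuples $(\gamma_e)_e$. The words with $\omega_e\in\gamma_e\Pi$ have the required property.
\end{proof}

\begin{lem}\label{lem:chain}
There is $C_\Pi$, independent of $L$, with the following property. For every sequence of cells $\Delta_j=\lambda_j+\Delta$ and all words $\omega^1,\dots,\omega^J$,
\[
m\Bigl(\bigcap_{j=1}^JT_{L\lambda_j}^{-1}U_L(\omega^j)\Bigr)\leq C_\Pi^Je^{-L\cdot\gain}.
\]
\end{lem}
\begin{proof}
For $\gamma_1,\dots,\gamma_j\in\Gamma$ let $\mathcal G(\gamma_1,\dots,\gamma_j)$ be the set of $g\in G$ such that
\[
ga_{L(\lambda_i+e)}^{-1}\in\gamma_i\omega^i_eO_\rho\qquad(i\leq j,\ e\in\mathcal V).
\]
Our set is the projection of the union of the sets $\mathcal G(1,\gamma_2,\dots,\gamma_J)$. A Bowen ball over $Q$ depends only on $h_Q$, and $\mathcal V$ contains the corners of $\Delta$. Hence
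\begin{equation}\label{eq:inball}
\mathcal G(\gamma_1,\dots,\gamma_j)\subseteq g_0B_{3\rho}(LK_j)\quad\text{for each }g_0\in\mathcal G(\gamma_1,\dots,\gamma_j).
\end{equation}

Fix $j\geq2$ and $g_0\in\mathcal G(\gamma_1,\dots,\gamma_{j-1})$. We count the $\gamma_j$ for which the next set is non-empty. The numbers $h_{K_{j-1}}(\alpha)$ are integers, so $z\mapsto\per(K_{j-1}\cup\{z\})$ is affine on each polytope in the subdivision of $\Delta_j$. Its minimum on $\Delta_j$ is therefore attained at some $z=\lambda_j+e$ with $e\in\mathcal V$.

For each $\gamma_j$ to be counted, pick $g\in\mathcal G(\gamma_1,\dots,\gamma_j)$. Then
\[
gB_\rho\bigl(L(K_{j-1}\cup\{z\})\bigr)\subseteq g_0B_{5\rho}(LK_{j-1})\cap\gamma_j\omega^j_eO_{3\rho}a_{Lz}.
\]
As $\gamma_j$ varies, the sets $\gamma_j\omega_e^jO_{3\rho}$ cover each point $O_\Pi(1)$ times. Comparing volumes by Lemma \ref{lem:bowen}, we find that the number of $\gamma_j$ is
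\[
\ll_\Pi\exp\bigl(L[\per(K_{j-1}\cup\{z\})-\per(K_{j-1})]\bigr).
\]
By \eqref{eq:inball}, each final set has measure $\ll e^{-L\per(K_J)}$. The product of these bounds is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cost}]
Translating $Q_N$ and moving $\nu_N$ accordingly, we may assume that $Q_N\subseteq[-RN,RN]^r$. Put $x=\mu_0(Y)$, and fix $p$ and $0<\eps<x/2$. Take $\Pi$ from Lemma \ref{lem:words} and $C_0$ from Proposition \ref{prop:iso}. Then fix $\eta>0$ and a large $L$, and let $U$ be the union given by Lemma \ref{lem:words}.

Since $U$ is open, $\nu_N^{Q_N}(U)>x-\eps$ for large $N$. For $v_0\in L\Delta$ let $E(y)$ be the union of the cells $\lambda+\Delta$ with $v_0+L\lambda\in Q_N$ and $T_{v_0+L\lambda}y\in U$. Averaging over $v_0$, we find one for which $\int|E(y)|\dif\nu_N\geq(x-\eps)|Q_N|/L^r$. Always $|E(y)|\leq(1+o(1))|Q_N|/L^r$. Hence the set
\[
\mathcal Y\coloneqq\left\{y\mid |E(y)|\geq(x-2\eps)|Q_N|/L^r\right\}
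\]
has $\nu_N$-measure at least $\eps/2$, and $m(\mathcal Y)\geq e^{-\kappa N-o(N)}$.

For $y\in\mathcal Y$ apply Proposition \ref{prop:iso} to $E(y)$, with $M=2RN/L$. There are $e^{O(n)}$ connected unions of $n$ cells through a given cell, and each has $2^n$ subsets. So the resulting set of cells takes at most $M^{O(1)}e^{O(C_0M)}$ values. For each such set fix an order of maximal gain. There are at most $e^{\eta LC_0M}$ ways to assign words to its cells. By Lemma \ref{lem:chain},
\[
m(\mathcal Y)\leq M^{O(1)}\bigl(CC_\Pi e^{\eta L}\bigr)^{C_0M}\exp\left[-w(p)\bigl((x-2\eps)|Q_N|\bigr)^{1/r}+2R\eps N\right].
\]
Comparing the two bounds as $N\to\infty$ gives
\[
w(p)\bigl((x-2\eps)V\bigr)^{1/r}\leq\kappa+2R\eps+2RC_0\left(\eta+\frac{\log(CC_\Pi)}L\right).
\]
Let $L\to\infty$, then $\eta\to0$, then $\eps\to0$, and take the supremum over $p$.
\end{proof}

\subsection{Rigid Spaces}\label{sec:rigid}
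From here to the end of \S\ref{sec:ld} we assume that $Y$ is rigid, that $\varphi$ has compact support, and that $\sigma,\beta>0$. By the ergodic decomposition, every finite $A$-invariant measure is the sum of a multiple of $m$ and a measure of zero entropy.

\begin{cor}\label{cor:upper}
Fix $R,s>0$. As $k\to\infty$, uniformly over convex $Q$ of diameter at most $Rk$,
\[
m\bigl(S(Q)\geq sk^r\bigr)\leq\exp\left[-\bigl(w_*(s/\beta)^{1/r}-o(1)\bigr)k\right].
\]
\end{cor}
\begin{proof}
Suppose that along a sequence the events for $Q_k$ have measure at least $e^{-\kappa k}$. Let $\nu_k$ be $m$ conditioned on them. The events are non-empty, so $|Q_k|\gg k^r$. Along a subsequence, $|Q_k|/k^r\to V>0$ and $\nu_k^{Q_k}\to\mu$. The sets $Q_k$ form a F\o lner sequence, so $\mu$ is $A$-invariant. Let $\mu_0$ be its part of zero entropy. Then $s/V\leq\mu(\varphi)=\mu_0(\varphi)\leq\beta\mu_0(Y)$, and Theorem \ref{thm:cost} gives $\kappa\geq w_*(s/\beta)^{1/r}$.
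\end{proof}

\begin{lem}[Making a droplet]\label{lem:drop}
Let $K$ be a dilate of $W$ and $\eps>0$. There are functions $D_k\colon Y\to[0,1]$, which are $O(1)$-local on $kK$ and satisfy $m(D_k)\asymp e^{-k\per(K)}$, such that
\[
\frac{m\bigl(D_kS(Q_k)\bigr)}{m(D_k)}\geq(1-\eps)\beta|kK|-o(k^r)
\]
for all convex $Q_k\supseteq kK$ of diameter $O(k)$. The implied constants may depend on $\eps$.
\end{lem}
\begin{proof}
Take an invariant probability measure $\mu$ with $\mu(\varphi)>(1-\eps/3)\beta$. The set where $S(kK)\geq(1-2\eps/3)\beta|kK|$ has $\mu$-measure bounded below. So it contains a point $y_k$ of a fixed compact set. Fix $\rho$ so small that $g\mapsto y_kg$ is injective on $O_{5\rho}$, and that $S(kK)\geq(1-\eps)\beta|kK|$ on $y_kB_{2\rho}(kK)$.

Put $n_k(g)=\inf\{\rho'\mid g\in B_{\rho'}(kK)\}$. Define $D_k(y_kg)=\min(1,2-n_k(g)/\rho)$ for $g\in B_{2\rho}(kK)$, and $D_k=0$ elsewhere. By Lemma \ref{lem:bowen}, $D_k$ is local and has the stated integral. The same lemma shows that translation by $u_\alpha(s)$ moves $\nu_k\coloneqq D_km/m(D_k)$ by $O(|s|e^{kh_K(\alpha)})$ in total variation.

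It remains to prove that $\nu_k(S(Q_k\setminus kK))=o(k^r)$. Split $Q_k\setminus kK$ into at most $|\Phi|$ convex pieces, on each of which some root satisfies $\alpha>kh_K(\alpha)$. Pieces of volume $o(k^r)$ are negligible. Let $R_k$ be a piece of volume $\gg k^r$, and let $\mu'$ be a limit of $\nu_k^{R_k}$. It is $A$-invariant.

Translation by $u_\alpha(s)$ moves $(T_v)_*\nu_k$ by $O(|s|e^{kh_K(\alpha)-\alpha(v)})$. The average of this over $v\in R_k$ tends to $0$, so $\mu'$ is $u_\alpha$-invariant. Hence so is its part of zero entropy. But a probability measure invariant under $A$ and $u_\alpha$ has entropy at least $|\alpha(v)|$ for $T_v$, by \cite[Theorems 7.6 and 7.9]{EL}. Thus $\mu'$ is a multiple of $m$, and $\mu'(\varphi)=0$.
\end{proof}

\section{Large Deviations}\label{sec:ld}
For a convex body $Q$ and $c>0$ define
\[
\mathcal R_c(N,t)\coloneqq\min_{0\leq x\leq t}\left[\frac{(t-x)^2}{2\sigma^2|NQ|}+c\left(\frac x\beta\right)^{1/r}\right].
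\]

\begin{thm}\label{thm:main}
Keep the assumptions of \S\ref{sec:rigid}. Let $t=t_N$ satisfy $t/N^{r/2}\to\infty$ and $\limsup t/N^r<\beta V_Q$. Then
\[
(1-o(1))\,\mathcal R_{w_*}(N,t)\leq-\log m\bigl(S(NQ)\geq t\bigr)\leq(1+o(1))\,\mathcal R_w(N,t).
\]
By Proposition \ref{prop:const}, the two bounds agree for $\SL_3(\R)$ and for $\SL_2(\R)^r$.
\end{thm}

Put $k=t^{1/r}$. We may pass to a subsequence along which $k/N$ converges and
\[
\frac{t^2}{2\sigma^2|NQ|\,k}\to\lambda\in[0,\infty].
\]
If $\lambda=0$, both minima are eventually attained at $x=0$, and the theorem is Proposition \ref{prop:mdp}. Assume that $\lambda>0$. Then $N^{r/(2r-1)}\ll k\ll N$, so powers of $N$ are $e^{o(k)}$. Moreover,
\[
\frac{\mathcal R_c(N,t)}k\to\mathcal J_c(\lambda)\coloneqq\min_{0\leq s\leq1}\left[\lambda(1-s)^2+c(s/\beta)^{1/r}\right].
\]
The function $\mathcal J_c$ is continuous on $(0,\infty]$, with $\mathcal J_c(\infty)=c\beta^{-1/r}$.

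\subsection{The Upper Bound on the Measure}
\paragraph{Reduction to independent blocks.}
Fix $0<\lambda'<\lambda$ and a large integer $M$. Put $L=Hk$, where $\delta H>w_*\beta^{-1/r}$. Consider the $M^r$ translates by $L\Z^r$ of the grid of side $ML$. In each of them shrink the cubes to side $(M-1)L$ and intersect them with $NQ$. We obtain $M^r$ families which are $L$-separated, and almost every point of $NQ$ is covered by exactly $(M-1)^r$ of them.

So if $S(NQ)\geq t$, one of the families $\{Q_j\}$ has $\sum S(Q_j)\geq(1-1/M)^rt$. By Corollary \ref{cor:indep} it is enough to bound
\begin{equation}\label{eq:goal}
\Prob\Bigl(\sum_jZ_j\geq(1-1/M)^rt-1\Bigr),
\end{equation}
where the $Z_j$ are independent copies of the $S(Q_j)$. There are $O(N^r/k^r)$ of them, and each $Q_j$ is convex of diameter $O(k)$. We now truncate, as in \cite{Nag,BKLP}. For a small $\eps>0$ put $\hat Z_j=Z_j1_{Z_j\leq\eps t}$.

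\paragraph{Small blocks.}
We claim that if $\eps$ is small enough, then uniformly in $j$ and in $0<\tau\leq2\lambda'$
\begin{equation}\label{eq:small}
\log\E e^{\theta\hat Z_j}\leq\theta^2\left(\tfrac12\sigma^2|Q_j|+o(k^r)\right),\qquad\theta\coloneqq\tau k/t.
\end{equation}
Put $\zeta=\hat Z_j/k^{r/2}$ and $\xi=\theta k^{r/2}\leq2\lambda'$. Theorem \ref{thm:conc} gives
\[
\Prob(Z_j\geq x)\ll e^{-c'x^2/k^r}+e^{-cx^{1/r}}.
\]
For $0\leq x\leq\eps t$ we have $2\theta x\leq4\lambda'\eps^{1-1/r}x^{1/r}\leq cx^{1/r}/2$. Integrating the tail, we get $\E e^{2\xi\zeta}=O(1)$. By \eqref{eq:cum} all moments of $\zeta$ are bounded. Hence the variables
\[
\Psi\coloneqq(e^{\xi\zeta}-1-\xi\zeta)/\xi^2\leq\zeta^2\max(1,e^{\xi\zeta})
\]
are uniformly integrable.

Take any sequence of parameters along which $\xi\to\xi_0$ and $\sigma^2|Q_j|/k^r\to q$. By \eqref{eq:cum} and \eqref{eq:var}, $\zeta$ tends in law to a centered Gaussian of variance $q$. So $\E\Psi\to(e^{\xi_0^2q/2}-1)/\xi_0^2$, which is read as $q/2$ if $\xi_0=0$. Since $\E\zeta\leq0$,
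\[
\log\E e^{\xi\zeta}\leq\log(1+\xi^2\E\Psi)=\xi^2(q/2+o(1)).
\]
This proves \eqref{eq:small}. Sum it over any set $\mathcal S$ of indices and take $\tau=2\lambda's$. For large $N$, Markov's inequality gives
\begin{equation}\label{eq:gauss}
\Prob\Bigl(\sum_{j\in\mathcal S}\hat Z_j\geq st\Bigr)\leq e^{-\lambda's^2k}\qquad(0\leq s\leq1).
\end{equation}

\paragraph{Big blocks.}
Call $j$ big if $Z_j>\eps t$. We have $Z_j=O(t)$, and by monotonicity Corollary \ref{cor:upper} is uniform for $s$ in compact subsets of $(0,\infty)$. The probability that at least $1/\eps$ indices are big is therefore at most
\[
\exp\left[-\bigl(w_*\beta^{-1/r}\eps^{1/r-1}-o(1)\bigr)k\right],
\]
which is negligible.

Otherwise there are $N^{O(1)}$ possibilities for the set of big indices and for the integer parts of their values. Fix one, and let the sum of these integer parts be $st$. By Corollary \ref{cor:upper} and the subadditivity of $x^{1/r}$, its probability is at most $\exp[-(w_*(s/\beta)^{1/r}-o(1))k]$. The other blocks are independent of the big ones, and we apply \eqref{eq:gauss} to them. Thus \eqref{eq:goal} is at most $e^{-(\mathcal J-o(1))k}$, where
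\[
\mathcal J=\min_{s\geq0}\left[w_*(s/\beta)^{1/r}+\lambda'\bigl((1-1/M)^r-s\bigr)_+^2\right].
\]
As $M\to\infty$ and $\lambda'\to\lambda$, this tends to $\mathcal J_{w_*}(\lambda)$. The first inequality of the theorem follows.

\subsection{The Lower Bound on the Measure}
Fix $0<s\leq1$, with $s=1$ if $\lambda=\infty$, and fix $\eps>0$. We shall construct $F\colon Y\to[0,1]$ such that
\begin{equation}\label{eq:mass}
m(F)\geq\exp\left[-\bigl(\lambda(1-s)^2+w(s/\beta)^{1/r}+o(1)\bigr)k\right],
\end{equation}
where $\infty\cdot0=0$, and such that $\nu\coloneqq Fm/m(F)$ satisfies
\begin{equation}\label{eq:mean}
\nu\bigl(S(NQ)\bigr)\geq(1-\eps-o(1))t.
\end{equation}
This is enough. Indeed, $S(NQ)\ll N^r$, so \eqref{eq:mean} implies $\nu(S(NQ)\geq(1-2\eps)t)\gg N^{-r}$. The Haar measure of this event is then $\gg N^{-r}m(F)$. Apply this with $t/(1-2\eps)$ in place of $t$, let $\eps\to0$, and optimize $s$.

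Let $K$ be the dilate of $W$ of volume $s/\beta$, so that $\per(K)=w(s/\beta)^{1/r}$. Let $D=D_k$ be given by Lemma \ref{lem:drop}. We are free to translate $Q$, as $m$ is invariant.

\paragraph{A droplet alone.}
Let $s=1$ and $F=D$. If $k\asymp N$, the hypothesis $\limsup t/N^r<\beta V_Q$ lets us assume that $kK\subseteq NQ$. Then \eqref{eq:mean} is Lemma \ref{lem:drop}.

In all remaining cases $k=o(N)$. We assume that $0$ is interior to $Q$. Put $L=Hk$, where $H$ is a large constant, and $\mathcal C=[-2L,2L]^r\subseteq NQ$. We may assume that $kK\subseteq[-L,L]^r$. Lemma \ref{lem:drop} gives
\begin{equation}\label{eq:cube}
m\bigl(DS(\mathcal C)\bigr)/m(D)\geq(1-\eps-o(1))st.
\end{equation}
The set $NQ\setminus\mathcal C$ splits into $2r$ convex pieces, each $L$-apart from $kK$. By Proposition \ref{prop:dec}, their contribution to \eqref{eq:mean} is at most $N^{O(1)}e^{-\delta L}/m(D)=o(1)$ in absolute value. This settles the case $s=1$.

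\paragraph{A droplet in a biased background.}
Now let $s<1$. Then $\lambda<\infty$, so $t^2\asymp kN^r$ and $k\ll N^{2/3}$. Put $J=\log N$, and cut $NQ$ into $O(J)$ layers by the hyperplanes $v_1\in(N/J)\Z$. Call a layer active if its volume is at least $2N^r/J^2$ and it does not touch $\{v_1=0\}$.

From each active layer remove the slab of width $L$ along its upper hyperplane. This leaves a convex set $P_i$ of volume at least $N^r/J^2$. The numbers $x_i=|P_i|/|NQ|$ satisfy $J^{-2}\ll x_i\ll J^{-1}$ and $\sum x_i=1-o(1)$.

Put $t_i=(1-s)x_it$ and $F_i=\min(1,(S(P_i)-t_i)_+)$. We have $t_i^2/|P_i|\asymp x_ik$, while $t_i^{1/r}\asymp x_i^{1/r}k$. So each $P_i$ is in the Gaussian range, and Proposition \ref{prop:mdp} gives, uniformly in $i$,
\begin{equation}\label{eq:Fi}
-\log m(F_i)\sim\lambda(1-s)^2x_ik.
\end{equation}
Define $F=D\prod_iF_i$. The family formed by $\mathcal C$ and the $P_i$ is $L$-separated, and all our locality constants are $N^{O(1)}$. If $H$ is large, the errors in Proposition \ref{prop:dec} are less than $e^{-2k}m(D)\prod m(F_i)$. Hence $m(F)\sim m(D)\prod m(F_i)$, which proves \eqref{eq:mass}.

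In the same way, $\nu(S(\mathcal C))$ differs by $o(1)$ from the left side of \eqref{eq:cube}. Wherever $F>0$ we also have $\sum S(P_i)\geq(1-s-o(1))t$. So \eqref{eq:mean} follows once we show that the rest of $NQ$ contributes $o(t)$.

\paragraph{The remainder.}
The rest has volume $o(N^r)$. It splits into $O(J)$ convex sets $R$, each of which lies in one layer and is $L$-apart from $kK$. The set $R$ is covered by $V_R=|R|+O(N^{r-1})$ unit cubes, so $\sum V_R=o(N^r)$.

Fix $R$. Bound by $1$ the factors $F_i$ from its own layer and from the two adjacent layers. By \eqref{eq:Fi} this loses a factor $e^{O(k/J)}$. The remaining $P_i$, together with $R$ and $kK$, are $L$-separated. Proposition \ref{prop:dec}, applied with a Lipschitz cutoff of $S(R)$, gives
\[
\nu\bigl(|S(R)|\geq x\bigr)\leq e^{O(k/J)}m\bigl(|S(R)|\geq x-1\bigr)+e^{-k}.
\]
By Theorem \ref{thm:conc} this implies $\nu(|S(R)|)\ll\sqrt{V_Rk/J}+(k/J)^r$. Summing with the Cauchy--Schwarz inequality,
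\[
\sum_R\nu(|S(R)|)\ll\Bigl(k\sum_RV_R\Bigr)^{1/2}+k^rJ^{1-r}=o(t).
\]
This proves \eqref{eq:mean}, and with it Theorem \ref{thm:main}.\qed

\section{Applications to Equidistribution}
We return to an arbitrary space $Y$ as in \S\ref{sec:setting}.

\begin{thm}\label{thm:equi}
Let $Q$ be a convex body containing $0$, and let $\nu_N$ be a tight sequence of probability measures. Assume that for some $\rho>0$ and $\kappa\geq0$
\[
\sup_y\nu_N\bigl(yB_\rho(NQ)\bigr)\leq e^{-(\per(Q)-\kappa)N+o(N)}.
\]
Let $\mu$ be a weak-$*$ limit of $\nu_N^{NQ}$.
\begin{enumerate}[label=(\alph*)]
\item There is $C$, depending only on $Y$, such that
\[
\mu(Y)\geq1-C\kappa^r/|Q|,\qquad|\mu(f)-m(f)|\leq C\kappa^r/|Q|
\]
for every $1$-Lipschitz $f\in C_c(Y)$ with $|f|\leq1$.
\item If $Y$ is rigid, then $\mu\geq\bigl(\mu(Y)-(\kappa/w_*)^r/|Q|\bigr)m$.
\item Let $Y$ be a compact rigid quotient of $\SL_3(\R)$ or $\SL_2(\R)^r$. If $Q=W$ and $\kappa=(1-\theta)\per(W)$ with $0<\theta\leq1$, then $\mu\geq(1-(1-\theta)^r)m$. The constant cannot be improved.
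\end{enumerate}
\end{thm}
\begin{proof}
By tightness we may discard mass $o(1)$ and assume that $g\mapsto yg$ is injective on $O_{1/N}$ for $\nu_N$-almost every $y$. Convolve $\nu_N$ with the normalized Haar measure on $B_{1/N}(NQ)$. This does not change the limit $\mu$. The density of the new measure at $y$ is $\nu_N(yB_{1/N}(NQ))/m_G(B_{1/N}(NQ))$. By Lemma \ref{lem:bowen} we may therefore assume that $\nu_N\leq e^{\kappa N+o(N)}m$.

(a) Apply Theorem \ref{thm:conc} to $\varphi=f-m(f)$. For fixed $x>0$,
\[
\nu_N\bigl(|S(NQ)|\geq xN^r\bigr)\leq\exp\left[(\kappa-cx^{1/r}+o(1))N\right].
\]
This tends to $0$ if $x>(\kappa/c)^r$, and then $|\mu(f)-m(f)|\leq x/|Q|$. The constant $c$ does not depend on the support of $f$. Letting $f$ increase to $1$ gives the bound on $\mu(Y)$.

(b) Apply Theorem \ref{thm:cost} to the part of $\mu$ of zero entropy.

(c) Here $\per(W)=w_*|W|^{1/r}$, so the inequality follows from (b). For sharpness let $\theta<1$ and $K=(1-\theta)W$. Take $y$ on a compact $A$-orbit; such orbits exist by \cite{PR}. For small $\rho$, let $\nu_N$ be $m$ conditioned on $yB_\rho(NK)$. The hypothesis holds by Lemma \ref{lem:bowen}. By the same lemma, if $v$ is interior to $K$ and $g\in B_\rho(NK)$, then $T_{Nv}(yg)$ is exponentially close to $yA$. Hence $\mu(yA)\geq|K|/|W|=(1-\theta)^r$.
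\end{proof}

\appendix
\section{The Isoperimetric Constant in Large Rank}\label{app}
We prove Proposition \ref{prop:const}(c). Here $r=n-1$. The body $\{\max_\alpha\alpha\leq1\}$ has $\per=n(n-1)$. Sorting its points by the smallest diagonal entry splits it into $n$ parallelepipeds of volume $1$. Hence $w\leq n^2$, and it remains to show that $w_*\geq(1-o(1))n^2$.

After a unimodular change of variables, $u$ ranges over $\{u\in\R^n\mid\sum u_i=0\}$, with coordinates $u_1,\dots,u_{n-1}$, and the roots are $e_i-e_j$. Let $q$ be the standard Gaussian density and $p(u)=\sqrt{2\pi n}\prod_iq(u_i)$. This is the law of $n$ independent Gaussians minus their mean. By truncation and monotone convergence, $w(p)\leq w_*$ for this $p$ as well. A Gaussian integral gives
\[
p_{e_i-e_j}(u)=p(u)\,\mathcal K(u_i-u_j),\qquad\mathcal K(x)\coloneqq\sqrt\pi\,e^{x^2/4}.
\]
Hence $\det\Theta=p^r\mathcal D$, where $\mathcal D$ is a principal cofactor of the Laplacian of the complete graph with weights $\mathcal K(u_i-u_j)$. The number $n\mathcal D$ is the product of the non-zero eigenvalues of this Laplacian. By Jensen's inequality,
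\begin{equation}\label{eq:jensen}
r\log\frac{w(p)}r=(r-1)\log\E_p\bigl[(p\mathcal D)^{1/(r-1)}\bigr]\geq\E_p\log p+\E_p\log\mathcal D.
\end{equation}
The first term on the right is $n\int q\log q+O(\log n)$.

Fix $H\geq2$ and replace $\mathcal K$ by $\mathcal K_H=\min(\mathcal K,H)$. This can only decrease $\mathcal D$. The new Laplacian, divided by $n$, has its non-zero eigenvalues in $[1,H]$. It is within Hilbert--Schmidt distance $H$ of the diagonal matrix with entries $d_i=n^{-1}\sum_j\mathcal K_H(u_i-u_j)\in[1,H]$. The Hoffman--Wielandt inequality gives
\[
\log\mathcal D\geq n\log n+\sum_i\log d_i-O_H(\sqrt n).
\]
By the law of large numbers, $\E_p\log d_i\to\int q\log(\mathcal K_H*q)$. As $H\to\infty$, the function $\mathcal K_H*q$ increases to $\mathcal K*q=1/q$. The two integrals therefore cancel in the limit, and the right side of \eqref{eq:jensen} is at least $n\log n-o(n)$. Thus $w_*\geq(1-o(1))n^2$.\qed

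\end{document}
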